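\documentclass{article}
\usepackage[text={6.5in,9.3in},centering]{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\title{Reaction-diffusion fronts without a speed in stationary random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A reaction front in a statistically homogeneous medium is expected to move, on large scales, with a deterministic speed that depends only on its direction. For combustion fronts in two and three dimensions this is known if the medium is isotropic or has a finite range of dependence. The general stationary ergodic case has remained open. We show that the expectation is false in every dimension $d\geq3$. In the first part, we treat the Allen-Cahn equation with a small heterogeneous forcing. A Melnikov reduction shows that two crossed laminates create a saddle in the dependence of the front speed on the front slope. A sparse random family of thin walls then makes the front alternate forever between two different mean speeds. In the second part, we obtain the same conclusion for $u_t=\Delta u+a(x,\omega)f(u)$ with suitable $f$ of ignition or monostable type. In all cases the coefficient $a$ is smooth, stationary, mixing and uniformly close to $1$, and homogenization fails almost surely for every bounded initial region with $C^1$ boundary.
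\end{abstract}

\noindent{\bf Highlights}
\begin{itemize}
\item Stochastic homogenization can fail for bistable, ignition and monostable reactions when $d\geq3$
\item The failure needs neither pinning nor a heterogeneity of large amplitude
\item Weak periodic heterogeneities can make the effective law of motion non-convex
\end{itemize}

\section{Introduction}
Flames, phase boundaries and invading populations usually travel through media that vary on scales much shorter than the distances covered. A standard model is
\begin{equation}\label{eq:RD}
u_t=\Delta u+F(x,u,\omega),\qquad x\in\R^d,
\end{equation}
where $F(x,0,\omega)=F(x,1,\omega)=0$, the state $u=1$ invades the state $u=0$, and $\omega$ labels the realization of the medium. Homogenization is the statement that the invaded region, seen from far away, evolves by a deterministic law. For periodic media there is an extensive theory, see \cite{Rossi,Xin} and the references therein.

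For stationary ergodic media, the picture depends on the reaction. Fronts of KPP type are governed by the linearization at $u=0$, and they homogenize in all dimensions \cite{GF,LS,Zl}. Ignition fronts have deterministic speeds when $d=1$ \cite{NR}. For ignition reactions and $d\leq3$, Lin and Zlato\v{s} \cite{LZ} showed that localized data spread with a deterministic Wulff shape. They proved homogenization when this shape has no corners, in particular for isotropic media. Zhang and Zlato\v{s} \cite{ZZ} removed isotropy for media with a finite range of dependence and for certain limits of these. Armstrong and Cardaliaguet \cite{AC} treat forced mean curvature motion, again with a finite range of dependence. These works leave two basic questions open. {\it Does a planar front in a stationary ergodic medium always have an asymptotic speed? Are stationarity and ergodicity enough for homogenization outside the KPP class?}

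We answer both questions negatively for every $d\geq3$. We do so for the weakly forced Allen-Cahn equation
\begin{equation}\label{eq:AC}
U_t=\Delta U+U-U^3+\varepsilon a(x,\omega)(1-U^2),
\end{equation}
which has the form \eqref{eq:RD} in the variable $u=\frac12(1+U)$, and for the combustion model
\begin{equation}\label{eq:comb}
u_t=\Delta u+a(x,\omega)f(u).
\end{equation}

Our starting point is the work of Bastiaansen, Doelman and Kaper \cite{BDK} on the one-dimensional Allen-Cahn equation. There, a small heterogeneity acts on the position $\phi$ of a front through a Melnikov function $\mathcal R(\phi)$, its projection onto the translation mode. A periodic heterogeneity yields a periodic $\mathcal R$, whose zeroes pin fronts. We use a periodic $\mathcal R$ {\it without} zeroes, and let $\phi$ depend on the transverse variables. A front parallel to a laminate then moves with the harmonic mean of $\mathcal R$, whereas a strongly tilted front feels the larger arithmetic mean. With two laminates, the orientation halfway between them is a saddle: one tilt speeds the front up, and the perpendicular tilt slows it down. This is derived in Sec.~\ref{sec:front}.

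In Sec.~\ref{sec:walls} we add thin walls of all sizes, slightly fast ones normal to $e_1$ and slightly slow ones normal to $e_2$. Because of the saddle, one large wall dictates the speed of the front, whatever the smaller walls do. This gives Theorem~\ref{th:AC} for \eqref{eq:AC}. Combustion fronts are not slow, so the same reduction does not apply to them. In Sec.~\ref{sec:comb} we recover the saddle from a resonance between fine laminates in $a$ and a small ripple in $f$. This gives Theorem~\ref{th:comb}, which covers ignition and monostable reactions. We close with a discussion of what the examples leave undecided.

\begin{remark}\rm
The hierarchy of walls is an idea of Ziliotto \cite{Zi}, who used long segments to disprove stochastic homogenization for non-convex Hamilton-Jacobi equations. Feldman and Souganidis \cite{FS} identified a strict saddle of the Hamiltonian as the underlying mechanism, and a viscous example is given in \cite{FFZ}. In those works the Hamiltonian is chosen freely. Equation \eqref{eq:RD} has isotropic diffusion and no gradient term, so the saddle has to be produced by the reaction alone. That is the new step here.
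\end{remark}

\begin{remark}\rm
Front equations of the type derived in Sec.~\ref{sec:front} are studied in \cite{DY}, and phase reduction in periodic media in \cite{DLX}. Ding and Giletti \cite{DG} prescribed bistable speeds in finitely many directions, using reactions tailored to the wave profile. The ripple of Sec.~\ref{sec:comb} is in the same spirit.
\end{remark}

\subsection{The setting}\label{sec:setting}
Throughout, $d\geq3$. Let $\R^d$ act on a probability space by measure-preserving maps $\Upsilon_x$. A field $a$ is {\it stationary} if $a(x+x',\omega)=a(x',\Upsilon_x\omega)$. Our actions are {\it mixing}, and hence ergodic: $\mathbb P(A\cap\Upsilon_xB)\to\mathbb P(A)\mathbb P(B)$ as $|x|\to\infty$, for all events $A,B$.

For an open set $D$ and $L>0$, let $u$ solve \eqref{eq:RD} with $u(0,\cdot)=\mathbf 1_{LD}$, and put $u^L(t,x)=u(Lt,Lx)$. Homogenization requires $u^L$ to converge to a deterministic limit as $L\to\infty$. We say that {\it homogenization fails} if the following holds whenever $D$ is the half-space $\{x_3<0\}$ or a non-empty bounded open set with $C^1$ boundary. There are a deterministic ball $\mathcal B\subset(0,\infty)\times\R^d$ and a deterministic sequence $L_n\to\infty$ such that the events
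\begin{equation}\label{eq:fail}
\{u^{L_n}\geq\tfrac34\text{ on }\mathcal B\}\quad(n\text{ odd}),\qquad
\{u^{L_n}\leq\tfrac14\text{ on }\mathcal B\}\quad(n\text{ even})
\end{equation}
have probabilities bounded away from $0$ for large $n$, and almost surely infinitely many of each kind occur.

In that case $u^L$ almost surely has no limit, even as a distribution, and it has no deterministic limit in probability. For the half-space we have $LD=D$, so \eqref{eq:fail} concerns a single solution. It shows that the initially planar front has no asymptotic speed.

We write $\sigma_1=1$ and $\sigma_2=-1$. The index $j=1$ refers to fast walls and subsolutions, and $j=2$ to slow walls and supersolutions.

\section{The slow dynamics of a nearly planar front}\label{sec:front}
In this section we reduce \eqref{eq:AC} to an equation for the front position, and we determine how the mean speed depends on the slope.

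\subsection{Derivation of the front equation}
Let $\Phi(s)=\tanh(s/\sqrt2)$, so that $\Phi''+\Phi-\Phi^3=0$ and $1-\Phi^2=\sqrt2\,\Phi'$. We introduce
\[
\eta=\sqrt2\,\varepsilon,\qquad \tau=\eta t,\qquad y=\sqrt\eta\,(x_1,x_2),\qquad
\Gamma=\frac{\int\Phi'(s)^2\cos s\,ds}{\int\Phi'(s)^2\,ds}=\frac{3\pi}{2\sqrt2\sinh(\pi/\sqrt2)},
\]
and consider the heterogeneity
\begin{equation}\label{eq:aAC}
a=a_0(y,x_3)+\alpha^2\kappa\,b(x),\qquad
a_0(y,x_3)=1+\frac\alpha\Gamma\sum_\pm\cos(x_3\pm2y_2+\vartheta_\pm).
\end{equation}
Here $0<\alpha\leq1$, $\kappa=\frac1{170}$ and $|b|\leq1$. For now, the phases $\vartheta_\pm$ are constants. All estimates are uniform in $b$ and $\vartheta_\pm$. The Melnikov function of $a_0$ is
\begin{equation}\label{eq:R}
\mathcal R(y,\phi)=\frac{\int a_0(y,\phi-s)\Phi'(s)^2\,ds}{\int\Phi'(s)^2\,ds}
=1+\alpha\sum_\pm\cos(\phi\pm2y_2+\vartheta_\pm).
\end{equation}

Let $\phi(\tau,y)$ be smooth, with bounded derivatives of orders one to four. We substitute
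\begin{equation}\label{eq:V}
V=\Phi(s)+\eta\,w(s,\tau,y),\qquad s=\phi(\tau,y)-x_3,
\end{equation}
into $\cP_{\rm AC}V:=V_t-\Delta V-V+V^3-\varepsilon a(1-V^2)$. If $w$ is bounded in $C^2$, then, uniformly,
\[
\cP_{\rm AC}V=\eta\left[\Phi'\,(\phi_\tau-\Delta_y\phi-a)-\Phi''|\nabla_y\phi|^2-\mathcal Lw\right]+\cO(\eta^2),
\qquad\mathcal L=\partial_s^2+1-3\Phi^2 .
\]
We choose $w$ so that $\mathcal Lw=\Phi'\,[\mathcal R(y,\phi)-a_0(y,\phi-s)]-\Phi''|\nabla_y\phi|^2$. Since $\mathcal L(\Phi'W)=(\Phi'^2W')'/\Phi'$, a solution is
\begin{align*}
w&=\frac\alpha\Gamma\,{\rm Re}\Big[w_1(s)\sum_\pm e^{i(\phi\pm2y_2+\vartheta_\pm)}\Big]-\frac12s\,\Phi'(s)|\nabla_y\phi|^2,\\
w_1(s)&=\Phi'(s)\int_0^s\frac1{\Phi'(r)^2}\int_{-\infty}^r\Phi'(q)^2(\Gamma-e^{-iq})\,dq\,dr .
\end{align*}
By the definition of $\Gamma$, the inner integral vanishes at $r=\infty$, so it is $\cO(\Phi'(r)^2)$ on $\R$. Hence $w$ and its first and second derivatives are $\cO((1+|s|)\Phi'(s))$. We have obtained the following.

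\begin{lemma}\label{lem:red}
The function \eqref{eq:V} satisfies $|V-\Phi(s)|\leq C\eta(1+|s|)\Phi'(s)$ and
\[
\cP_{\rm AC}V=\eta\,\Phi'(s)\left[\phi_\tau-\Delta_y\phi-\mathcal R(y,\phi)-\alpha^2\kappa\,b(x)\right]+\cO(\eta^2).
\]
The constants depend only on the bounds for the derivatives of $\phi$.
\end{lemma}

\subsection{The saddle created by two crossed laminates}
Along a front with slope $P\in\R^2$, the phases $\theta_\pm$ of the two cosines in \eqref{eq:R} have gradients $K_\pm=P\pm(0,2)$. To leading order, $\partial_\tau-\Delta_y$ therefore acts on functions of $\theta=(\theta_+,\theta_-)$ as the operator $\mathcal D_P$ defined by
\[
\mathcal D_P\,e^{i(m\theta_++n\theta_-)}=\left[i(m+n)+|mK_++nK_-|^2\right]e^{i(m\theta_++n\theta_-)} .
\]
Put
\begin{equation}\label{eq:h}
\chi_1(\theta;P)=\sum_\pm\frac{|K_\pm|^2\cos\theta_\pm+\sin\theta_\pm}{1+|K_\pm|^4},\qquad
h(P)=-\frac12\sum_\pm\frac1{1+|K_\pm|^4}.
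\end{equation}
The mean of $-\chi_1\sum_\pm\sin\theta_\pm$ is $h(P)$. Its other Fourier modes have either $|m+n|=2$ or $(m,n)=\pm(1,-1)$. The symbol of $\mathcal D_P$ has modulus at least $2$ on the former and equals $16$ on the latter. So there is a real trigonometric polynomial $\chi_2(\theta;P)$, with coefficients smooth in $P$, such that
\begin{equation}\label{eq:cell}
\mathcal D_P\chi_1=\sum_\pm\cos\theta_\pm,\qquad
\mathcal D_P\chi_2=-\chi_1\sum_\pm\sin\theta_\pm-h(P).
\end{equation}
As we shall see, $\alpha^2h(P)$ is the leading correction to the speed. We write $h_0=h(0)=-\frac1{17}$.

\begin{lemma}\label{lem:saddle}
For $j=1,2$ and $|p|\leq1$ we have $\sigma_j(h(pe_j)-h_0)\geq0$. If also $p^2\geq\frac12$, then $\sigma_j(h(pe_j)-h_0)\geq2\kappa$.
\end{lemma}
{\bf Proof.} The function $h(pe_1)=-1/(1+(4+p^2)^2)$ increases with $p^2$, and it equals $-\frac4{85}=h_0+2\kappa$ at $p^2=\frac12$. Next, $h(pe_2)=-\frac12[N(2-p)+N(2+p)]$, where $N(r)=1/(1+r^4)$ is convex and decreasing for $r\geq1$. Convexity gives $h(pe_2)\leq h_0$. For $|p|\geq\frac12$ we have $h(pe_2)\leq-\frac12N(\frac32)=-\frac8{97}<-\frac6{85}=h_0-2\kappa$. \hfill$\Box$

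\subsection{Fronts with a ridge or a valley}
Fix $j\in\{1,2\}$ and $Y\in\R$, and let
\begin{equation}\label{eq:Psi}
\Psi(y)=-\sigma_j\sqrt{\alpha^{-6}+(y_j-Y)^2},\qquad P(y)=\nabla_y\Psi .
\end{equation}
Then $P$ is parallel to $e_j$, $|P|\leq1$, and every derivative of $P$ is $\cO(\alpha^3)$. Moreover, $|P|^2\geq\frac12$ where $|y_j-Y|\geq\alpha^{-3}$. Lemma~\ref{lem:saddle} and $|b|\leq1$ give the inequality on which both constructions rest:
\begin{equation}\label{eq:key}
\sigma_j\big(h(P)+\kappa b-h_0\big)\geq\kappa
\qquad\text{wherever }|y_j-Y|\geq\alpha^{-3}\text{ or }b=\sigma_j .
\end{equation}
Thus $b$ has to be controlled only in a slab of fixed width.

For any constant $Z$, set $\lambda_j=h_0+\frac12\sigma_j\kappa$ and
\begin{equation}\label{eq:phi}
\begin{gathered}
\psi=(1+\alpha^2\lambda_j)\tau+\Psi(y)+Z,\qquad \theta_\pm=\psi\pm2y_2+\vartheta_\pm,\\
\phi=\psi+\alpha\chi_1(\theta;P)+\alpha^2\chi_2(\theta;P).
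\end{gathered}
\end{equation}
The chain rule gives $(\partial_\tau-\Delta_y)\chi_i=\mathcal D_P\chi_i+\cO(\alpha^2)$, and Taylor's formula gives
\[
\mathcal R(y,\phi)=1+\alpha\sum_\pm\cos\theta_\pm-\alpha^2\chi_1\sum_\pm\sin\theta_\pm+\cO(\alpha^3).
\]
By \eqref{eq:cell}, $\phi_\tau-\Delta_y\phi-\mathcal R(y,\phi)=\alpha^2(\lambda_j-h(P))+\cO(\alpha^3)$. Together with \eqref{eq:key}, this proves the next lemma.

\begin{lemma}\label{lem:tent}
If $\alpha$ is sufficiently small, the function \eqref{eq:phi} satisfies
\[
\sigma_j\left[\phi_\tau-\Delta_y\phi-\mathcal R(y,\phi)-\alpha^2\kappa b\right]\leq-\tfrac14\alpha^2\kappa
\]
wherever $|y_j-Y|\geq\alpha^{-3}$ or $b=\sigma_j$. Each derivative of $\phi$ is bounded uniformly in $Y$, $Z$ and $\vartheta_\pm$.
\end{lemma}

\section{Random media with fast and slow walls}\label{sec:walls}
We now specify $b$. We also let the phases $\vartheta_\pm$ drift slowly, for the sole purpose of making the medium mixing. Let $T_n=2^{n^2}$, and let $j(n)=1$ for odd $n$ and $j(n)=2$ for even $n$.

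\begin{lemma}\label{lem:medium}
Let $\ell\geq1$, $0<\nu\leq1$ and $\xi_\pm\in\R^d$. On a probability space with a mixing action of $\R^d$, there are smooth fields $b$ and $\vartheta_\pm$ with the following properties.
\begin{itemize}
\item[(i)] The fields $b$ and $e^{i(\xi_\pm\cdot x+\vartheta_\pm(x))}$ are stationary, and $|b|\leq1$. For $m\geq1$ we have $|\nabla^mb|\leq C_m$ and $|\nabla^m\vartheta_\pm|\leq C_m\nu$, where $C_m$ depends only on $m$ and $d$.
\item[(ii)] Fix points $x^n\in\R^d$ and $\delta\in(0,1)$. With $j=j(n)$, let $E_n$ be the event that, for some $\zeta\in\R$ with $|\zeta-x^n_j|\leq\delta T_n$,
\[
b=\sigma_j\quad\text{on}\quad\{x:\ |x-x^n|_\infty\leq T_n,\ |x_j-\zeta|\leq\ell\}.
\]
Then $\liminf_n\mathbb P(E_n)>0$. Almost surely, $E_n$ occurs for infinitely many odd and infinitely many even $n$.
\end{itemize}
\end{lemma}
The proof is given in Appendix~\ref{ap:medium}. The next lemma reduces our problem to finding a subsolution that is faster than a supersolution. We write $\cP u=u_t-\Delta u-F(x,u,\omega)$.

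\begin{lemma}\label{lem:crit}
Let $b$ and $\ell$ be as in Lemma~\ref{lem:medium}, and let $F$ be Lipschitz in $u\in[-1,2]$ with a deterministic constant $\Lambda$. Let $c_1>c_2>0$ and $C_0$ be deterministic. Suppose that for every $\omega$ and $X\in\R^d$ there are smooth functions $u_1$ and $u_2$ on $[0,\infty)\times\R^d$, with values in $[-1,1]$ and $[0,2]$ respectively, such that
\begin{itemize}
\item[(B1)] $\sigma_j\cP u_j\leq0$ wherever $|x_j-X_j|\geq\ell$ or $b(x)=\sigma_j$;
\item[(B2)] $u_1(0,\cdot)\leq\mathbf 1_{\{x_3<X_3\}}\leq u_2(0,\cdot)$;
\item[(B3)] $u_1\geq\frac78$ where $x_3-X_3\leq c_1t-|x_1-X_1|-C_0$, and\\
$u_2\leq\frac18$ where $x_3-X_3\geq c_2t+|x_2-X_2|+C_0$.
\end{itemize}
Then homogenization fails.
\end{lemma}
{\bf Proof.} Put
\[
c_*=\frac{c_1+c_2}2,\qquad t_*=\min\Big\{\frac1{8(\Lambda+1)},\frac1{4c_1}\Big\},\qquad
\delta=\frac{t_*(c_1-c_2)}{2(5+c_1)}<\frac{t_*}2 .
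\]
Let $x^0$ maximize $x_3$ on $\overline D$, with $x^0=0$ for the half-space. The outer normal at $x^0$ is $e_3$. Hence, for some $r>0$,
\[
\{x_3-x^0_3<-\delta r\}\subset D\subset\{x_3-x_3^0<\delta r\}\qquad\text{within the cube }|x-x^0|_\infty\leq r .
\]
Take $L_n=T_n/r$ and $x^n=L_nx^0$. Suppose that $E_n$ occurs, write $T=T_n$, and move the origin to $x^n$. Let $u$ be the solution with initial value $\mathbf 1_{L_nD}$. We use $u_j$ with $j=j(n)$, $X_j=\zeta$ and $X_3=-\sigma_j\delta T$.

In the cube $|x|_\infty\leq T$, the function $q=\sigma_j(u_j-u)$ satisfies $q_t-\Delta q\leq\Lambda|q|$, by (B1). Also $q(0,\cdot)\leq0$ by (B2), and $q\leq1$ on the boundary. The maximum principle gives
\[
q\leq2e^{(\Lambda+1)t-T}\sum_{i=1}^d\cosh x_i .
\]
Thus $q\leq2de^{-T/4}$ for $t\leq2t_*T$ and $|x|_\infty\leq T/2$. This region contains the space-time ball with center $T(t_*,c_*t_*e_3)$ and radius $\delta T$. On that ball,
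\[
\sigma_j\big(c_jt-(x_3-X_3)\big)-|x_j-X_j|\geq\left[\tfrac12t_*(c_1-c_2)-(4+c_1)\delta\right]T=\delta T .
\]
For large $n$, (B3) now shows that $u\geq\frac34$ on the ball if $j=1$, and $u\leq\frac14$ if $j=2$. So $E_n$ implies the event \eqref{eq:fail}, where $\mathcal B$ has center $(rt_*,x^0+rc_*t_*e_3)$ and radius $\delta r$. Lemma~\ref{lem:medium}(ii) completes the proof. \hfill$\Box$

\begin{remark}\label{rem:shift}\rm
In both applications, $u_j$ contains a free constant $Z$ and comes with a function $s(t,x)$ such that
\[
-C-|x_j-X_j|\leq\sigma_j(s-c_jt+x_3-Z)\leq C .
\]
Moreover, $u_1\leq0$ and $u_2\leq\frac18$ where $s\leq-S$, while $u_1\geq\frac78$ and $u_2\geq1$ where $s\geq S$. The constants $C$ and $S$ do not depend on $X$, $Z$ or $\omega$. The choice $Z=X_3-\sigma_j(S+C)$ then gives (B2) and (B3), with $C_0=2(S+C)$.
\end{remark}

\section{The randomly forced Allen-Cahn equation}\label{sec:AC}
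Fix a small $\alpha$ as in Lemma~\ref{lem:tent}. Put $\ell=\alpha^{-3}\eta^{-1/2}$ and $Y=\sqrt\eta\,X_j$, and let $V$ be given by \eqref{eq:V} and \eqref{eq:phi}. By Lemmas~\ref{lem:red} and \ref{lem:tent}, there is a constant $M\geq1$, independent of $\eta$, such that
\[
\sigma_j\cP_{\rm AC}V\leq-\tfrac14\alpha^2\kappa\eta\,\Phi'(s)+M\eta^2
\]
on the set appearing in (B1). In the manner of Fife and McLeod \cite{FM}, we absorb the error by a vertical shift, $V_j=V-\sigma_jM\eta^2$. This adds $M\eta^2(1-3\Phi^2)+\cO(\eta^3)$ to the left-hand side. Since $1-3\Phi^2=-2+3\sqrt2\,\Phi'$, we find on the same set, for small $\eta$,
\begin{equation}\label{eq:strict}
\sigma_j\cP_{\rm AC}V_j\leq-\left(\tfrac14\alpha^2\kappa\eta-3\sqrt2M\eta^2\right)\Phi'-M\eta^2+\cO(\eta^3)\leq-\tfrac12\eta^2 .
\end{equation}

Next we bound the range of $V_j$, using the constant $C$ of Lemma~\ref{lem:red}. If $C\eta(1+|s|)\leq1/\sqrt2$, then $|V-\Phi|\leq\frac12(1-\Phi^2)\leq1-|\Phi|$. Otherwise $|s|$ is at least of order $1/\eta$, and $|V-\Phi|\leq\eta^3$. So $|V|\leq1+\eta^3$ for small $\eta$, and hence $V_1\leq1$ and $V_2\geq-1$.

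Now fix $\eta$. Take $b$ and $\vartheta_\pm$ from Lemma~\ref{lem:medium}, with $\xi_\pm=e_3\pm2\sqrt\eta\,e_2$, and replace the constant phases by $\vartheta_\pm(x)$ in both $a$ and $V_j$. The first and second derivatives of $V_j$ with respect to $(x,\vartheta_+,\vartheta_-)$ are uniformly bounded. The replacement therefore changes $\cP_{\rm AC}V_j$ by $\cO(\nu)$ at each point. For small $\nu$, \eqref{eq:strict} yields (B1) for $u_j=\frac12(1+V_j)$.

Finally, $V_j\to\pm1-\sigma_jM\eta^2$ uniformly as $s\to\pm\infty$, and
\[
s=c_jt-x_3+Z+\Psi(y)+\cO(1),\qquad c_j=\eta(1+\alpha^2\lambda_j),\qquad c_1-c_2=\eta\alpha^2\kappa>0 .
\]
So Remark~\ref{rem:shift} and Lemma~\ref{lem:crit} apply. As $\alpha$ may be taken arbitrarily small, we have proved our first main result.

\begin{theorem}\label{th:AC}
Let $d\geq3$ and $\delta_0>0$. For every sufficiently small $\varepsilon>0$, there is a smooth, stationary, mixing field $a$ with $|a-1|\leq\delta_0$ for which homogenization of \eqref{eq:AC} fails in the sense of Sec.~\ref{sec:setting}. Each derivative of $a$ is bounded independently of $\varepsilon$ and $\omega$.
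\end{theorem}

\section{Ignition and monostable reactions}\label{sec:comb}
We call $f\in C^\infty([0,1])$ an {\it ignition function} with threshold $u_{\rm ig}\in(0,1)$ if $f=0$ on $[0,u_{\rm ig}]\cup\{1\}$, $f>0$ on $(u_{\rm ig},1)$, and $f'(1)<0$. In this section, all reactions are extended by $0$ outside $[0,1]$.

\begin{theorem}\label{th:comb}
Let $d\geq3$ and $\delta_0>0$, and let $f_0$ be an ignition function. There are an ignition function $f$ with the same threshold, and a smooth, stationary, mixing field $a$ with uniformly bounded derivatives, such that $|f-f_0|\leq\delta_0$, $|a-1|\leq\delta_0$, and
\begin{itemize}
\item homogenization of \eqref{eq:comb} fails in the sense of Sec.~\ref{sec:setting};
\item it also fails for the monostable reaction $a(x,\omega)[f(u)+\varsigma u(1-u)]$, for all sufficiently small $\varsigma>0$.
\end{itemize}
\end{theorem}
The rest of this section contains the proof, apart from one computation that is carried out in Appendix~\ref{ap:res}.

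\subsection{A resonant heterogeneity}
It is classical \cite{BNS} that there are $c_0>0$ and a profile $\Phi$ with $\Phi'>0$, $\Phi(-\infty)=0$, $\Phi(\infty)=1$ and $c_0\Phi'=\Phi''+f_0(\Phi)$. From now on $\Phi$ denotes this profile. We rescale $x$ and $t$ so that $c_0=1$, and normalize $\Phi(0)=u_{\rm ig}$. Then $\Phi'=\Phi$ on $(-\infty,0]$. Since $(1,0)$ is a saddle of the profile equation, $\Phi'/(1-\Phi)$ and $-\Phi''/\Phi'$ have the same positive limit at $+\infty$. In particular,
\begin{equation}\label{eq:tails}
\Phi(1-\Phi)\leq C\Phi'.
\end{equation}
The function $g=f_0(\Phi)/\Phi'=1-\Phi''/\Phi'$ vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and has a finite limit greater than $1$ at $+\infty$. All its derivatives are bounded, because $g'=f_0'(\Phi)-g(1-g)$.

The Melnikov average for this wave is
\[
\langle m\rangle=\int m\,\Xi\,dv\Big/\int\Xi\,dv,\qquad\Xi(v)=e^{-v}\Phi'(v)^2,\qquad\Xi'/\Xi=1-2g .
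\]
Choose $\mu\in C_c^\infty((0,\infty))$ with $\mu^2\leq g$ and $\gamma:=\kappa\langle2\mu^2-g\rangle>0$, for instance $\sqrt g$ times a wide cut-off. For small $\rho>0$ we now set
\[
\alpha=\rho^2,\qquad k=\rho^{-5},\qquad y=\sqrt k\,(x_1,x_2),\qquad\beta_\pm=kx_3\pm2y_2+\vartheta_\pm,
\]
and define
\begin{equation}\label{eq:af}
f(\Phi(v))=\Phi'(v)\big[g(v)+2\rho\,\mu(v)\cos kv\big],\qquad
a=1+\rho\sum_\pm\cos\beta_\pm+\alpha^2\kappa\,b(x).
\end{equation}
For small $\rho$, $f$ is an ignition function with threshold $u_{\rm ig}$, and both $f-f_0$ and $a-1$ are $\cO(\rho)$.

The product $af$ contains the terms $\alpha\Phi'\mu\cos(kv+\beta_\pm)$, which take over the role of the cosines in \eqref{eq:R}. They respond to tilts of size $k^{-1/2}$. The geometric effect of such a tilt on the speed is $\cO(\rho^5)$, which is smaller than the effect $\alpha^2=\rho^4$ of the saddle.

For $u=\Phi(v(t,x))$ we have $u_t-\Delta u-af(u)=\Phi'(v)\,\mathcal N[v]$, where
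\begin{equation}\label{eq:N}
\begin{gathered}
\mathcal N[v]=v_t-\Delta v-1-(1-g(v))(|\nabla v|^2-1)-G(x,v),\\
G(x,v)=a(x)\big[g(v)+2\rho\mu(v)\cos kv\big]-g(v).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:res}
Let the phases $\vartheta_\pm$ be constant and $|b|\leq1$. Fix $\lambda\in\R$ and a smooth function $w:\R\to\R$ that is bounded together with its derivatives. With $\Psi$ and $P$ as in \eqref{eq:Psi}, put
\[
s=(1+\alpha^2\lambda)t-x_3+Z+\Psi(y)/k,\qquad v_0=\Sigma(s),\qquad\text{where }\Sigma'=1+\alpha^2w(\Sigma),\ \Sigma(0)=0 .
\]
For small $\rho$ there is a smooth function $v=v_0+\cO(\rho^7)$ such that
\begin{equation}\label{eq:res}
\mathcal N[v]=\rho^4\left[\lambda-w'-(1-2g)w-\mu^2h(P)-\kappa g\,b(x)\right]+\cO(\rho^5),
\end{equation}
where $w$, $w'$, $g$ and $\mu$ are evaluated at $v_0$. For fixed $\rho$, the first and second derivatives of $v$ with respect to $(x,\vartheta_+,\vartheta_-)$ are bounded. All bounds are uniform in $t$, $x$, $Y$, $Z$, $\vartheta_\pm$ and $b$.
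\end{lemma}

\subsection{Sub- and supersolutions}
Put $\ell=\alpha^{-3}k^{-1/2}$, $Y=\sqrt k\,X_j$ and $m_j=h_0\mu^2+\sigma_j\kappa(2\mu^2-g)$. On the set appearing in (B1), inequality \eqref{eq:key} and $\mu^2\leq g$ give
\begin{equation}\label{eq:mj}
\sigma_j\big(\mu^2h(P)+\kappa gb-m_j\big)=\mu^2\big[\sigma_j(h(P)+\kappa b-h_0)-\kappa\big]+\kappa(g-\mu^2)(1+\sigma_jb)\geq0 .
\end{equation}
The function
\[
w_j(v)=\frac1{\Xi(v)}\int_{-\infty}^v(\langle m_j\rangle-m_j)\,\Xi=-\frac1{\Xi(v)}\int_v^\infty(\langle m_j\rangle-m_j)\,\Xi
\]
solves $w_j'+(1-2g)w_j=\langle m_j\rangle-m_j$. It is bounded, because $\Xi'/\Xi$ has a positive limit at $-\infty$ and a negative limit at $+\infty$. By the equation, its derivatives are bounded as well.

We apply Lemma~\ref{lem:res} with $w=w_j$ and
\[
\lambda=\lambda_j:=\langle m_j\rangle-\tfrac12\sigma_j\gamma=h_0\langle\mu^2\rangle+\tfrac12\sigma_j\gamma .
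\]
Neither depends on $\rho$. By \eqref{eq:res} and \eqref{eq:mj}, $\sigma_j\mathcal N[v]\leq-\frac12\gamma\rho^4+\cO(\rho^5)$ on the set in (B1). We fix $\rho$ so small that this is at most $-\frac14\gamma\rho^4$.

Now take $b$ and $\vartheta_\pm$ from Lemma~\ref{lem:medium}, with $\xi_\pm=ke_3\pm2\sqrt k\,e_2$. Inserting $\vartheta_\pm(x)$ into $a$ and $v$ changes $\mathcal N[v]$ by $\cO(\nu)$. For small $\nu$ we thus have
\begin{equation}\label{eq:Nstrict}
\sigma_j\mathcal N[v]\leq-\tfrac18\gamma\rho^4\qquad\text{wherever }|x_j-X_j|\geq\ell\text{ or }b=\sigma_j .
\end{equation}

It remains to adjust the tails. Let $F=a[f(u)+\varsigma(u(1-u))_+]$ with $\varsigma\geq0$, and choose $u_*\in(u_{\rm ig},1)$ such that $f$ is non-increasing on $[u_*,\infty)$. For $0<\delta<\frac12(1-u_*)$ we set
\[
u_1=\Phi(v)-\delta,\qquad u_2=(1+\delta)\Phi(v),
\]
each with its own $v$. Then
\begin{align*}
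\cP u_1&\leq\Phi'\mathcal N[v]+a\big[f(\Phi)-f(\Phi-\delta)\big],\\
\cP u_2&\geq(1+\delta)\Phi'\mathcal N[v]-a\big[f((1+\delta)\Phi)-f(\Phi)\big]-2a\varsigma\,\Phi(1-\Phi).
\end{align*}
The first bracket is non-positive unless $u_{\rm ig}\leq\Phi\leq\frac12(1+u_*)$, and it is always at most $C\delta$. The second is non-positive unless $\Phi\leq u_*$, and it is always at most $C\delta\Phi$. By \eqref{eq:tails}, both brackets are at most $C\delta\Phi'$, and the last term is $\cO(\varsigma\Phi')$. Hence \eqref{eq:Nstrict} implies (B1) if $\delta$ and $\varsigma$ are small.

Since $\frac12\leq\Sigma'\leq\frac32$, Remark~\ref{rem:shift} applies with $c_j=1+\rho^4\lambda_j$, and $c_1-c_2=\gamma\rho^4>0$. Lemma~\ref{lem:crit} now proves Theorem~\ref{th:comb}. \hfill$\Box$

\section{Discussion}
We have shown that for $d\geq3$ neither ergodicity nor mixing guarantees a front speed for bistable, ignition or monostable reactions.

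\medskip\noindent{\bf Relation to the positive results.} No front is pinned in these media. By comparison with the equations in which $a$ is replaced by $1\pm\delta_0$, fronts advance in every direction at nearly the unperturbed speed. For $d=3$, Theorem~\ref{th:comb} shows that the additional hypotheses in \cite{LZ,ZZ} cannot simply be dropped. Its second part shows the same for the KPP condition in \cite{Zl}. There is no conflict with the existence of a Wulff shape. Our subsolution relies on a front that is flat in the $x_2$-direction over distances comparable to the elapsed time, and fixed localized data do not provide one.

\medskip\noindent{\bf The plane.} We do not decide the case $d=2$. A front in the plane has a single slope, so Lemma~\ref{lem:saddle} has no counterpart there.

\medskip\noindent{\bf Prescribed reactions.} Theorem~\ref{th:AC} uses the standard cubic nonlinearity. In Theorem~\ref{th:comb}, the function $f$ is close to a given $f_0$ uniformly, but not in $C^1$. We do not know whether every ignition function $f$ admits a coefficient $a$ for which homogenization fails.

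\appendix
\section{The proof of Lemma \ref{lem:medium}}\label{ap:medium}
Let $\varrho$ be a smooth probability density supported in the unit ball.

\medskip\noindent{\bf The walls.} Let $\Pi_n$, $n\geq1$, be independent Poisson processes in $\R^d$ with intensities $T_n^{-d}$. Translations act on this family in a mixing way. Each $q\in\Pi_n$ carries a wall of generation $n$,
\[
\{x:\ |x-q|_\infty\leq3T_n,\ |x_{j(n)}-q_{j(n)}|\leq\ell+1\}.
\]
A given cube of half-side $r\leq T_m$ meets on average at most $C(r+\ell)/T_m$ walls of generation $m$. Hence, after removing an invariant null set, every bounded set meets only finitely many walls. Let $\tilde b(x)=\sigma_{j(n)}$ if $n$ is the highest generation of a wall containing $x$, and let $\tilde b(x)=0$ if there is no such wall. Then $b=\varrho*\tilde b$ has the properties stated in (i).

Let $A_n$ be the event that $\Pi_n$ has a point $q$ with $|q-x^n|_\infty\leq\delta T_n$. These events are independent, and each has probability $1-e^{-(2\delta)^d}$. Let $B_n$ be the event that a wall of generation $m>n$ meets the cube $|x-x^n|_\infty\leq T_n+1$. Then
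\[
\sum_n\mathbb P(B_n)\leq C\sum_n\sum_{m>n}\frac{T_n+\ell}{T_m}<\infty .
\]
Since $A_n\setminus B_n\subset E_n$, statement (ii) follows from the two Borel-Cantelli lemmas.

\medskip\noindent{\bf The phases.} Assign independent fair values $0$ or $1$ to the cubes of a uniformly shifted grid of side $3$, and convolve with $\varrho$. The resulting field $H$ is stationary and has a finite range of dependence. Since $H(0)$ equals each of $0$ and $1$ with positive probability, $|\mathbb Ee^{imH(0)}|<1$ for every integer $m\neq0$. Take independent copies $H_n$ of $H$ and an independent uniform angle $\vartheta^0$, and put
\[
\vartheta(x)=\vartheta^0+\sum_{n\geq1}\big[H_n(2^{-n}\nu x)-H_n(0)\big].
\]
The series converges locally uniformly, and $|\nabla^m\vartheta|\leq C_m\nu$ for $m\geq1$. Let $\Upsilon_x$ translate each $H_n$ by $2^{-n}\nu x$ and replace $\vartheta^0$ by $\xi\cdot x+\vartheta(x)$ modulo $2\pi$. This is a measure-preserving action, and $e^{i(\xi\cdot x+\vartheta(x))}$ is stationary for it.

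It suffices to check mixing on functions $e^{im\vartheta^0}Q$, where $Q$ is bounded and depends only on the restrictions of $H_1,\dots,H_M$ to a bounded set, for some $M$. Indeed, these functions span a dense subspace of $L^2$. Consider the inner product of one of them with the translate by $x$ of another. It vanishes if the two integers $m$ differ. If both are $0$, it factorizes for large $|x|$. If both equal $m\neq0$, then by independence it contains a factor $|\mathbb Ee^{imH(0)}|^2$ for each $n>M$ such that $2^{-n}\nu|x|$ exceeds the range of dependence. The remaining factor is bounded, so the inner product tends to $0$ as $|x|\to\infty$.

We take independent fields of this kind for $\xi_+$ and $\xi_-$, independent also of the walls. A finite product of mixing actions is mixing. \hfill$\Box$

\section{The proof of Lemma \ref{lem:res}}\label{ap:res}
We write $\nabla'=(\partial_{x_1},\partial_{x_2})$, and recall that $\alpha=\rho^2$ and $k^{-1}=\rho^5$. Expanding $G$ in \eqref{eq:N} gives
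\begin{equation}\label{eq:G}
G=G_{\rm r}+G_{\rm n}+\rho^4\kappa g(v)b+\cO(\rho^5),\qquad|\partial_vG|\leq C\rho k,
\end{equation}
with resonant and non-resonant parts
\begin{align*}
G_{\rm r}&=\alpha\mu(v)\sum_\pm\cos(kv+\beta_\pm),\\
G_{\rm n}&=\rho g(v)\sum_\pm\cos\beta_\pm+2\rho\mu(v)\cos kv+\rho^2\mu(v)\sum_\pm\cos(kv-\beta_\pm).
\end{align*}
We construct $v=v_0+v_1+v_2$, where $v_1$ compensates for $G_{\rm r}$ and $v_2$ for $G_{\rm n}$.

\medskip\noindent{\bf The slow part.} Since $\nabla's=k^{-1/2}P$ and $\Delta s=\Delta_y\Psi=\cO(\rho^6)$,
\begin{equation}\label{eq:v0}
\begin{aligned}
\partial_tv_0&=1+\rho^4(\lambda+w)+\cO(\rho^8),&\qquad\partial_{x_3}v_0&=-1-\rho^4w,\\
\Delta v_0&=\rho^4w'+\cO(\rho^6),&\nabla'v_0&=k^{-1/2}(1+\rho^4w)P .
\end{aligned}
\end{equation}

\noindent{\bf The resonant part.} Put $\theta_\pm=kv_0+\beta_\pm$. By \eqref{eq:v0},
\[
\partial_t\theta_\pm=k(1+\cO(\rho^4)),\quad\nabla'\theta_\pm=\sqrt k\,(K_\pm+\cO(\rho^4)),\quad
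\partial_{x_3}\theta_\pm=\cO(\rho^{-1}),\quad\Delta\theta_\pm=\cO(k\rho^4).
\]
In particular, $(\partial_{x_3}\theta_\pm)^2=\cO(k\rho^3)$ and $\nabla v_0\cdot\nabla\theta_\pm=\cO(k\rho^4)$. In the variable $x$ we also have $\nabla P=\cO(\sqrt k\rho^6)$ and $\Delta P=\cO(k\rho^6)$. For a fixed smooth function $Q$ with bounded derivatives, the chain rule therefore gives
\begin{equation}\label{eq:chain}
k^{-1}(\partial_t-\Delta)\,Q(v_0,\theta,P)=\mathcal D_PQ+\cO(\rho^3).
\end{equation}
Define
\[
v_1=k^{-1}\big[\alpha\mu(v_0)\chi_1(\theta;P)+\alpha^2\mu(v_0)^2\chi_2(\theta;P)\big]=\cO(\rho^7),\qquad\hat v=v_0+v_1 .
\]
Since $k\hat v+\beta_\pm=\theta_\pm+kv_1$, Taylor's formula gives
\[
G_{\rm r}(x,\hat v)=\alpha\mu\sum_\pm\cos\theta_\pm-\alpha^2\mu^2\chi_1\sum_\pm\sin\theta_\pm+\cO(\rho^6).
\]
Combining this with \eqref{eq:chain} and \eqref{eq:cell}, we obtain
\begin{equation}\label{eq:v1}
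(\partial_t-\Delta)v_1-G_{\rm r}(x,\hat v)=-\rho^4\mu^2h(P)+\cO(\rho^5).
\end{equation}
The same derivative bounds show that $\nabla'v_1=\cO(\rho^2k^{-1/2})$ and $\partial_{x_3}v_1=\cO(\rho^6)$, and that $\partial_tv_1$ and $\Delta v_1$ are $\cO(\rho^2)$.

\medskip\noindent{\bf The non-resonant part.} Each of the five terms of $G_{\rm n}(x,\hat v)$ has the form $B(\hat v)\cos k\varphi$, where $B$ is $\cO(\rho)$ in $C^2$ and $k\varphi$ is one of $\beta_\pm$, $k\hat v$ and $k\hat v-\beta_\pm$. By the bounds above, the time derivatives, gradients and Laplacians of $\hat v$ and $\varphi$ are $\cO(1)$. Moreover, $|\nabla\varphi|^2=n_\varphi+\cO(\rho^4)$, with $n_\varphi=1$, $1$ and $4$ respectively. Let $v_2$ be the sum of the five functions $B(\hat v)\cos(k\varphi)/(n_\varphi k^2)$. Then
\begin{equation}\label{eq:v2}
(\partial_t-\Delta)v_2=G_{\rm n}(x,\hat v)+\cO(\rho^5),\qquad v_2=\cO(\rho k^{-2}),\qquad\nabla v_2=\cO(\rho^6).
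\end{equation}

\noindent{\bf Conclusion.} Let $v=\hat v+v_2$. By \eqref{eq:G}, $G(x,v)-G(x,\hat v)=\cO(\rho^2/k)=\cO(\rho^7)$. Both $g(v)$ and $g(\hat v)$ equal $g(v_0)+\cO(\rho^7)$. The gradient bounds give $|\nabla v|^2-1=2\rho^4w+\cO(\rho^5)$. Inserting these estimates, \eqref{eq:v0}, \eqref{eq:v1} and \eqref{eq:v2} into \eqref{eq:N} yields
\[
\mathcal N[v]=\rho^4\left[\lambda+w-w'-2(1-g)w-\mu^2h(P)-\kappa gb\right]+\cO(\rho^5),
\]
which is \eqref{eq:res}. For fixed $\rho$, the bounds on the derivatives of $v$ follow from the explicit formulas, in which the phases occur only inside trigonometric functions. \hfill$\Box$

\end{document}
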